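\documentclass[11pt,a4paper]{article}
\usepackage[a4paper,hmargin=2.8cm,vmargin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\dd}{\mathsf{d}}
\DeclareMathOperator{\sgn}{sgn}

\title{The uniqueness threshold\\ for the one-dimensional Vlasov-Poisson system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the repulsive Vlasov-Poisson system on the line has a unique solution for every non-negative datum in $L^1\cap L^p$ if and only if $p\geq2$. For data in $L^1\cap L^2$, and slightly beyond, we prove for both signs of the interaction that there is a global Lagrangian solution, which is unique and stable among all measure solutions. No moments, regularity or bounds on the spatial density are assumed. In the repulsive case we then construct a compactly supported datum, which misses $L^2$ only by a power of a logarithm, with a continuum of energy-conserving Lagrangian solutions. No forcing is used. The uniqueness proof turns the anisotropic comparison of flows of \cite{BBC,CLS} into a nonlinear estimate.
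\end{abstract}

\section{Introduction and main results}

This paper concerns uniqueness for the Vlasov-Poisson system on the line,
\begin{equation}\label{eq:VP}
\left\{
\begin{array}{l}
\partial_t f+v\,\partial_x f+\partial_v(Ef)=0\,,\\[2mm]
E(t,x)=\frac{\gamma}{2}\int\sgn(x-y)\,\rho(t,y)\,dy\,,\\[2mm]
\rho(t,x)=\int f(t,x,v)\,dv\,.
\end{array}
\right.
\end{equation}
The unknown $f\geq0$ is the distribution at time $t\geq0$ of parallel charged sheets with position $x\in\R$ and velocity $v\in\R$. Its spatial density is $\rho$, and the field satisfies $\partial_xE=\gamma\rho$. The interaction is repulsive for $\gamma=1$, as in an electron beam, and attractive for $\gamma=-1$, as in plane-symmetric stellar dynamics.

Global classical solutions were obtained by Iordanskii \cite{Ior}. At the other end of the regularity scale, the one-dimensional system has served as a model for vortex sheets. In the periodic setting, Zheng and Majda \cite{ZM} proved existence for measure data, and Majda, Majda and Zheng \cite{MMZ} showed that uniqueness fails when charge concentrates at points. The known uniqueness theorems for rough solutions rely on a control of $\rho$. Bostan \cite{Bos} treats data dominated by an integrable decreasing function of $|v|$, and Hauray \cite{Hau} proves that a solution with $\rho\in L^1_tL^\infty_x$ is stable among measure solutions. In higher dimension the corresponding criterion is due to Loeper \cite{L}; it was extended to mildly unbounded densities in \cite{M,HM,CISS}.

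Counterexamples without concentration are very recent. Nguyen \cite[Section 7.3]{Ng} asked whether two Lagrangian solutions can share their initial datum, and in three dimensions such solutions were found in \cite{3D}. In one dimension, Iacobelli \cite{Ia2} proved non-uniqueness for the forced equation. To our knowledge, the problem for the unforced system \eqref{eq:VP} with data in $L^1\cap L^p$ has remained open for every $p\in[1,\infty]$. We solve it here for all $p$ in the repulsive case, and for $p\geq2$ in the attractive case.

By a \emph{measure solution} we mean a narrowly continuous family $(f_t)_{t\geq0}$ of finite non-negative measures on $\R^2$ which solves \eqref{eq:VP} in the sense of distributions, with $\sgn0=0$. Its \emph{characteristics} are the curves $X\in C^{1,1}_{\rm loc}([0,\infty))$ such that
\begin{equation}\label{eq:char}
\dot X=V\,,\qquad \dot V=E(t,X)\quad\text{for a.e. }t\,.
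\end{equation}
A solution is \emph{Lagrangian} if $f_t=f_0\circ Z(t,\cdot)^{-1}$, where $f_0\in L^1$ and $Z=(X,V)$ is an a.e.\ defined flow of \eqref{eq:char} which is invertible up to null sets and preserves the Lebesgue measure.

Our starting point is the way in which Crippa, Ligabue and Saffirio \cite{CLS}, building on \cite{CDL,BBC}, handle a point charge in a three-dimensional plasma. They compare two flows through the quantity
\begin{equation}\label{eq:aniso}
\frac{|X-\bar X|}{\delta_1}+\frac{|V-\bar V|}{\delta_2}\,,\qquad\delta_1\ll\delta_2\,,
\end{equation}
which makes room for a measure in the derivative of the force. Moreover, they estimate the singular field only after integrating it in time and against the charge. In their work this gives compactness of flows, hence existence. We show that in one dimension these two devices lead to uniqueness for the nonlinear problem, once the ratio $\delta_1/\delta_2$ is taken equal to the length of the time integration.

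For $\kappa\geq0$ we set
\[
\cN_\kappa(f)=\iint\Big(f+\frac{f^2}{\log^\kappa(e+f)}\Big)\,dx\,dv\,.
\]
We use the L\'evy-Prokhorov distance, which metrizes narrow convergence, in its coupling form. Namely, $\dd(f,g)$ is the infimum of those $\delta>0$ for which there is a non-negative measure $\pi$ on $\{|x-\bar x|+|v-\bar v|\leq\delta\}$ whose marginals are dominated by $f$ and $g$ respectively, and miss at most a mass $\delta$ of each.

\begin{theorem}\label{thm:uniq}
Let $\gamma\in\{-1,1\}$, $0\leq\kappa<2$, and let $f_0\geq0$ satisfy $\cN_\kappa(f_0)<\infty$. Then \eqref{eq:VP} has exactly one measure solution $f$ with datum $f_0$. It is Lagrangian, and its flow consists of homeomorphisms of $\R^2$. If $g$ is any measure solution and $\dd(f_0,g_0)<\delta\leq1/e$, then
\begin{equation}\label{eq:stab}
\dd(f_t,g_t)\leq\delta\,\exp\Big(C(1+t)\,|\log\delta|^{\frac{1+\kappa}{3}}\Big)\qquad\text{for all }t\geq0\,,
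\end{equation}
where $C$ depends only on an upper bound for $\cN_\kappa(f_0)$.
\end{theorem}

\begin{theorem}\label{thm:nonuniq}
Let $\gamma=1$. There exist $\kappa<\infty$ and a compactly supported $f_0\geq0$ with $\cN_\kappa(f_0)<\infty$, hence $f_0\in L^p$ for all $1\leq p<2$, such that \eqref{eq:VP} has a continuum of distinct global Lagrangian solutions with datum $f_0$. All of them conserve the energy
\begin{equation}\label{eq:energy}
H=\frac12\iint v^2f\,dx\,dv-\frac14\iint|x-y|\,\rho(x)\rho(y)\,dx\,dy
\end{equation}
and satisfy $\sup_t\|\rho(t)\|_{L^q}\leq Cq^\kappa$ for all $1\leq q<\infty$.
\end{theorem}

\noindent We add a few comments.
\begin{enumerate}
\item Theorem \ref{thm:uniq} covers $L^1\cap L^p$ for $p\geq2$, and also $L^1\cap L^{2,\infty}$ (take $\kappa>1$). Together with Theorem \ref{thm:nonuniq} it identifies $p=2$ as the threshold. This exponent is the one left invariant by the symmetry $f\mapsto\lambda f(t,\lambda x,\lambda v)$.
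\item The hypothesis of Theorem \ref{thm:uniq} puts no restriction on the initial spatial density. For any non-negative $\rho_0\in L^1$, the indicator function of $\{0<v<\rho_0(x)\}$ is admissible. Conversely, Theorem \ref{thm:nonuniq} shows that $\rho\in L^\infty_tL^q_x$ for all finite $q$ does not imply uniqueness.
\item Empirical measures of finitely many interacting sheets are measure solutions. Thus \eqref{eq:stab} gives the mean-field limit, with a rate and without cut-off, for all data in Theorem \ref{thm:uniq}.
\item We do not determine the critical value of $\kappa$. Our counterexample uses repulsion in an essential way, and we leave open the attractive case with $p<2$.
\end{enumerate}

The proof of Theorem \ref{thm:uniq} goes as follows. The force difference between two nearby trajectories is bounded by the charge lying close to them, as in \cite{Hau}. We cannot estimate this charge at a fixed time. However, slow particles occupy a small area of phase space, and fast ones leave quickly. This observation is familiar from the work of Pfaffelmoser \cite{Pf} and Schaeffer \cite{Sch}, and from that of Hauray and Jabin \cite{HJ}. The difficulty is to show that a fast particle is not slowed down or sent back, and we do so by an induction from large to small distances. The outcome is that, above the scale $\delta$ and on average over time intervals of length $\tau\sim|\log\delta|^{-(1+\kappa)/3}$, the field has Lipschitz constant of order $\tau^{-2}$. The weights \eqref{eq:aniso} with $\delta_1/\delta_2=\tau$ reduce the resulting growth rate to $\tau^{-1}=o(|\log\delta|)$. Weights depending logarithmically on the scale also appear in \cite{LaP,Ia1}.

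For Theorem \ref{thm:nonuniq} we build an infinite chain of switches. The $n$-th one consists of a heavy, nearly cold slab, which contracts almost to a point at time $1/n$, and of a light slab aimed at it. The light slab gets through only if it arrives on time. If it does, it goes on to cross the light slab of the next larger switch and delays it, so that this one is blocked. Hence consecutive switches have opposite outcomes. When the chain is truncated at the $N$-th switch, the outcome of the largest one depends on the parity of $N$. Cascades through infinitely many scales have recently been used for the two-dimensional Euler equations in \cite{Choi,HQSZ}, with different building blocks.

Section \ref{sec:flows} contains the flow estimate and the proof of Theorem \ref{thm:uniq}. Section \ref{sec:est} collects some properties of the repulsive dynamics, which are used in Section \ref{sec:proof} to prove Theorem \ref{thm:nonuniq}.

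\section{Lagrangian flows}\label{sec:flows}

\subsection{Setting and known results}

For every measure solution the field $E$ is a Borel function bounded by half the total mass, so the vector field $(v,E)$ grows at most linearly. We need the following three facts.

\medskip
\noindent\textbf{(F1)} \cite{Ior} Each non-negative $f_0\in C_c^\infty(\R^2)$ generates a global classical, hence Lagrangian, solution.

\smallskip
\noindent\textbf{(F2)} (Superposition principle, \cite[Theorem 3.4]{AC}.) For each measure solution $f$ and each $T>0$ there is a non-negative measure $\Pi_f$ on the solutions of \eqref{eq:char} in $[0,T]$ whose image under $X\mapsto(X(t),V(t))$ is $f_t$, for all $t\leq T$. We always take $T$ larger than the times under consideration.

\smallskip
\noindent\textbf{(F3)} \cite{DL} Let $b\in L^\infty_tW^{1,3}_{\rm loc}$ be divergence free, with $|b(t,z)|\leq C(1+|z|)$. Then $b$ has an a.e.\ defined, invertible, measure preserving flow $Z$, and $f_0\circ Z^{-1}$ is the only solution in $L^\infty_tL^{3/2}$ of the associated continuity equation with datum $f_0\in L^{3/2}$.

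\medskip
Let $\Phi(a)=a^2/\log^\kappa(e+a)$, with $0\leq\kappa<2$. Since $\log(e+a)\geq2a/(e+a)$, the function $\Phi(a)/a$ is non-decreasing. Therefore $\Phi$ is comparable, within a factor $2$, to the convex function $\int_0^a\Phi(a')\,da'/a'$. Moreover, for $0<\delta\leq1/e$,
\begin{equation}\label{eq:split}
\iint_{\{f\leq\delta^{-2}\}}f^2\leq C|\log\delta|^\kappa\,\cN_\kappa(f)\,,\qquad
\iint_{\{f>\delta^{-2}\}}f\leq C\delta\,\cN_\kappa(f)\,.
\end{equation}

\subsection{Flow estimate}

We first bound the charge that passes near a given characteristic.

\begin{lemma}\label{lem:tube}
Let $0\leq\kappa<2$, and let $f$ be a measure solution with $f_t\in L^1$ and $\cN_\kappa(f_t)\leq K$ for all $t$. There is $c=c(K)\in(0,\frac12]$ with the following property. Given $0<\delta\leq1/e$, set
\begin{equation}\label{eq:tau}
\tau=c\,|\log\delta|^{-\frac{1+\kappa}{3}}\,.
\end{equation}
Then for every characteristic $X$, every interval $I=[t_0,t_0+\tau]$ and every $r\geq\delta$,
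\begin{equation}\label{eq:tube}
\omega(r):=\int_I\rho_t\big([X(t)-r,X(t)+r]\big)\,dt\leq\frac{r}{16\,\tau}\,.
\end{equation}
\end{lemma}

\begin{proof}
The function $\omega$ is non-decreasing and bounded, so \eqref{eq:tube} holds for large $r$. It is thus enough to prove it for a given $r\geq\delta$ under the assumption that it holds for all radii at least $2r$. This assumption gives
\begin{equation}\label{eq:ind}
\omega(R)\leq\omega(2R)\leq\frac{R}{8\tau}\qquad\text{for all }R\geq r\,.
\end{equation}

\noindent\textit{Step 1: Relative velocities are almost constant.} Let $X'$ be another characteristic. Put $y=X'-X$ and $R=\max\{r,\max_I|y|\}$. Since $|\ddot y|\leq\rho_t([X-R,X+R])$ on $I$, by \eqref{eq:ind} the oscillation of $\dot y$ on $I$ is at most $R/(8\tau)$. By the mean value theorem, $|\dot y|\leq2R/\tau$ at some point of $I$. Hence
\begin{equation}\label{eq:w}
w:=\max\big\{r,\,|y(t_0)|,\,\tau|\dot y(t_0)|\big\}\leq3R\,.
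\end{equation}

\noindent\textit{Step 2: Time spent near $X$.} We claim that
\begin{equation}\label{eq:time}
\big|\{t\in I:|y(t)|\leq r\}\big|\leq\frac{4r\tau}{R}\leq\frac{12\,r\tau}{w}\,.
\end{equation}
The second inequality is \eqref{eq:w}. The first is obvious if $R\leq4r$ or if the set is empty. Otherwise $y$ varies by at least $3R/4$ on $I$, so $|\dot y|\geq3R/(4\tau)$ somewhere. By Step 1, $\dot y$ then has constant sign and $|\dot y|\geq R/(2\tau)$ on all of $I$. This proves \eqref{eq:time}.

\smallskip
\noindent\textit{Step 3: Integration against the charge.} Integrating \eqref{eq:time} with respect to $\Pi_f(dX')$ we find
\[
\omega(r)\leq12\,r\tau\iint\frac{f(t_0,x,v)}{w(x,v)}\,dx\,dv\,,\qquad
w(x,v)=\max\big\{r,|x-X(t_0)|,\tau|v-V(t_0)|\big\}\,.
\]
The region $\{w\geq1\}$ contributes at most $K$ to the integral. The region $\{f>\delta^{-2}\}$ contributes at most $CK$, by \eqref{eq:split} and because $w\geq\delta$. On the remaining set we use the Cauchy-Schwarz inequality, \eqref{eq:split}, and
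\[
\iint_{\{w<1\}}w^{-2}\,dx\,dv\leq\frac{4+8|\log\delta|}{\tau}\,.
\]
Altogether,
\[
\omega(r)\leq C(K)\,r\,\tau^{1/2}|\log\delta|^{\frac{1+\kappa}{2}}=C(K)\,c^{3/2}\,\frac r\tau\,,
\]
and \eqref{eq:tube} follows if $c$ is small enough.
\end{proof}

\begin{theorem}\label{thm:flow}
Let $f$ be as in Lemma \ref{lem:tube}, and let $g$ be a measure solution with $\dd(f_0,g_0)<\delta\leq1/e$. Let $\mathcal P$ be the set of all pairs $(X,\bar X)$ of characteristics of $f$ and of $g$ such that $|X-\bar X|+|V-\bar V|\leq\delta$ at time $0$. Then for all $t\geq0$
\begin{equation}\label{eq:flow}
\sup_{\mathcal P}\big(|X-\bar X|+|V-\bar V|\big)(t)\leq\delta\exp\Big(C(K)(1+t)|\log\delta|^{\frac{1+\kappa}{3}}\Big)\,,
\end{equation}
and $\dd(f_t,g_t)$ obeys the same bound.
\end{theorem}

\begin{proof}
\textit{Step 1: Coupling.} Take $\pi$ as in the definition of $\dd(f_0,g_0)$. Disintegrate $\Pi_f$ and $\Pi_g$ with respect to the initial point, and set
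\[
\Gamma=\int\Pi_{f,z}\otimes\Pi_{g,\bar z}\;\pi(dz,d\bar z)\,.
\]
This measure is concentrated on $\mathcal P$. Its marginals are dominated by $\Pi_f$ and $\Pi_g$ and miss at most a mass $\delta$ of each. With $\tau$ as in \eqref{eq:tau}, define
\[
Q(t)=\max\Big\{\delta,\ \sup_{\mathcal P}\,\sup_{[0,t]}\big(|X-\bar X|+\tau|V-\bar V|\big)\Big\}\,.
\]
Then $Q(0)=\delta$, and $Q$ is finite because the fields are bounded.

\smallskip
\noindent\textit{Step 2: Difference of the forces.} Let $I=[t_0,t_0+\tau]$, $Q_0=Q(t_0)$ and $Q_1=Q(t_0+\tau)$. Denote by $\bar E$ the field of $g$. For $(X,\bar X)\in\mathcal P$ and $t\in I$,
\[
|E(t,X)-\bar E(t,\bar X)|\leq\frac12\int\big|\sgn(X-X')-\sgn(\bar X-\bar X')\big|\,\Gamma(dX',d\bar X')+\delta\,.
\]
The two signs agree when $|X-X'|>2Q_1$. So the right-hand side is at most $\rho_t([X-2Q_1,X+2Q_1])+\delta$, and Lemma \ref{lem:tube} gives
\[
\int_I|E(t,X)-\bar E(t,\bar X)|\,dt\leq\frac{Q_1}{8\tau}+\delta\tau\,.
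\]

\noindent\textit{Step 3: Iteration.} Integrating \eqref{eq:char} over $I$ we obtain
\[
Q_1\leq2Q_0+2\tau\Big(\frac{Q_1}{8\tau}+\delta\tau\Big)\leq3Q_0+\frac{Q_1}{4}\,,
\]
that is, $Q_1\leq4Q_0$. Hence the left-hand side of \eqref{eq:flow} is at most $\tau^{-1}4^{1+t/\tau}\delta$, which proves \eqref{eq:flow}. Evaluating $\Gamma$ at time $t$ gives the bound on $\dd(f_t,g_t)$.
\end{proof}

\subsection{Compactness, existence and uniqueness}

\begin{lemma}[Compactness]\label{lem:comp}
Let $f^k$ be Lagrangian solutions with $f_0^k\to f_0$ in $L^1$. Along a subsequence, $f^k_t\rightharpoonup f_t$ weakly in $L^1$ for every $t$, and $f$ is a measure solution with datum $f_0$.
\end{lemma}

\begin{proof}
Each $f^k_t$ is a rearrangement of $f_0^k$, so the family is equi-integrable. The fields are uniformly bounded. Therefore, on bounded time intervals, the family is tight and the functions $t\mapsto\iint\varphi f^k_t$ are equi-Lipschitz for each $\varphi\in C_c^\infty$. The theorems of Dunford-Pettis and Ascoli-Arzel\`a provide the subsequence. Then $E^k\to E$ pointwise and boundedly, so $E^kf^k\rightharpoonup Ef$ by Egorov's theorem, and we can pass to the limit in \eqref{eq:VP}.
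\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:uniq}]
Truncating and mollifying $f_0$, we get non-negative $f_0^k\in C_c^\infty$ which converge to $f_0$ in $L^1$. Since $\Phi$ is comparable to a convex function, $\cN_\kappa(f_0^k)\leq2\cN_\kappa(f_0)$. By (F1), Lemma \ref{lem:comp} and lower semicontinuity, there is a solution $f$ with datum $f_0$ and $\cN_\kappa(f_t)\leq4\cN_\kappa(f_0)$ for all $t$. Theorem \ref{thm:flow} gives \eqref{eq:stab}. As $\kappa<2$, the right-hand side of \eqref{eq:stab} vanishes as $\delta\to0$, which proves uniqueness.

The field $E$ is bounded and continuous, because $\rho_t$ has no atoms. So a characteristic passes through every point at every time. By \eqref{eq:flow} with $g=f$, characteristics are uniquely determined by their initial point and depend continuously on it. The same proof works backward in time. Thus \eqref{eq:char} defines a flow of homeomorphisms $Z(t,\cdot)$. By uniqueness of characteristics, the flows of mollifications of $(v,E)$ and their inverses converge locally uniformly to $Z$ and $Z^{-1}$, so $Z$ preserves area. Finally $f_t=Z(t,\cdot)_\#f_0$ by (F2).
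\end{proof}

\section{Estimates for the repulsive dynamics}\label{sec:est}

From now on $\gamma=1$. In this section the datum is bounded and compactly supported, and $f$ is the solution given by Theorem \ref{thm:uniq}. Differentiating \eqref{eq:energy} along the flow shows that $H$ is conserved.

Let $M$ be the total mass. We work in the \emph{accelerated frame} $(x,v)\mapsto(x+Mt^2/4,\,v+Mt/2)$. It does not change the datum, and it turns \eqref{eq:char} into
\begin{equation}\label{eq:left}
\ddot X(t)=\rho_t\big((-\infty,X(t))\big)\,.
\end{equation}
In words, the acceleration of a particle is the mass on its left. Equation \eqref{eq:left} keeps its form if we shift the origin of time and measure time, mass and length in units $\theta$, $\mu$ and $\mu\theta^2$.

We identify particles with their initial points. We say that a set of particles lies to the left of another at a given time if all its positions are strictly smaller. Two sets \emph{touch} when they have a position in common.

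\begin{proposition}\label{prop:density}
Let $D$ be a set of particles on which $f_0\leq F$, and whose initial velocities lie in an interval of length $L$. Then the spatial density carried by $D$ is at most $FL$ at all times.
\end{proposition}

\begin{proof}
Let $y$ be the difference of two characteristics issued from $D$. By \eqref{eq:left} we have $y\ddot y\geq0$, so $|y|$ is convex. If $y(t)=0$, it follows that $|\dot y(t)|\leq|\dot y(0)|\leq L$. Thus the particles of $D$ located at a given point have velocities in an interval of length $L$, and $f\leq F$ along their trajectories.
\end{proof}

\begin{definition}\label{def:slab}
Denote time by $s$, with initial time $s_0\leq0$. Let $m,\eta>0$ and $0<b\leq\frac12$, let $\xi$ be a polynomial of degree at most two, and set
\[
W(s)=m\Big(b+\frac{s^2}{2}\Big)\,,\qquad Y_\ell=\xi+\ell\,W\,.
\]
The \emph{slab} with mass $m$, edge $\xi$, width $W$ and velocity spread $\eta$ is the parallelogram
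\[
\big\{\big(Y_\ell(s_0),\,\dot Y_\ell(s_0)+u\big):\ 0\leq\ell\leq1,\ |u|\leq\eta\big\}\,,
\]
carrying the uniform density of total mass $m$. We call $\ell$ the \emph{label} of a particle and $Y_\ell$ its \emph{reference trajectory}.
\end{definition}

Whatever other charges pass through it, a slab with small velocity spread stays almost ordered.

\begin{proposition}\label{prop:order}
Assume that the datum is the sum of a slab and of a non-negative, bounded, compactly supported function. Let $\beta\geq(18/b)^{1/2}$. For $s_0\leq s\leq1$, the mass of the slab lying to the left of one of its particles with label $\ell$ differs from $m\ell$ by at most $\beta^2\eta\,(2-s_0)^{\beta+1}$.
\end{proposition}

\begin{proof}
Let $\sigma(s)\in[0,1]$ be the supremum of $|\ell'-\ell|$ over the pairs of particles of the slab that have met by time $s$. Labels are uniformly distributed and initially ordered as positions are. So the quantity to be estimated is at most $m\sigma(s)$.

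Take two particles with $\ell'>\ell$, and let $y=X'-X$. Until their first meeting, $\ddot y$ is the total mass between them, so $\ddot y\geq m(\ell'-\ell)-2m\sigma$. Since $\ddot W=m$, up to that time
\[
y(s)\geq(\ell'-\ell)W(s)-G(s)\,,\qquad G(s):=2\eta(s-s_0)+2m\int_{s_0}^s(s-s')\sigma(s')\,ds'\,.
\]
The function $G$ is increasing, and $W(s')\geq\frac{mb}{9}(2-s)^2$ whenever $s'\leq s\leq1$. Evaluating at the first meeting time and taking the supremum over pairs, we get
\[
\ddot G(s)=2m\sigma(s)\leq\beta^2(2-s)^{-2}G(s)\,.
\]
The function $\bar G(s)=2\eta(2-s_0)^{\beta+1}(2-s)^{-\beta}$ satisfies the opposite differential inequality. At $s_0$ its value and derivative dominate those of $G$. Therefore $G\leq\bar G$ on $[s_0,1]$, and $m\sigma\leq\beta^2\eta(2-s_0)^{\beta+1}$.
\end{proof}

\section{Proof of Theorem \ref{thm:nonuniq}}\label{sec:proof}

\subsection{Construction of the initial datum}

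We fix a small absolute constant $\e>0$ and set $\beta=(18\,\e^{-13})^{1/2}$. We then fix an integer $n_0$, large in terms of $\e$. For $n\geq n_0$ let
\[
t_n=\frac1n\,,\qquad\theta_n=t_n-t_{n+1}=\frac{1}{n(n+1)}\,,\qquad\mu_n=\e^{2n}\,,\qquad T_n=t_n+2\e^6\theta_n\,.
\]
Note that $\frac12\leq\theta_{n+1}/\theta_n\leq1$. In the \emph{units of stage $n$}, time is $s=(t-t_n)/\theta_n$, while masses, velocities and lengths are divided by $\mu_n$, $\mu_n\theta_n$ and $\mu_n\theta_n^2$. The times $0$, $t_{n+1}$ and $T_n$ correspond to $s_0=-(n+1)$, $s=-1$ and $s=2\e^6$. For $k>n$, the time $t_k$ corresponds to a value $s\geq-(k-n)$.

Starting from $\xi_{n_0}=0$, we define polynomials $\zeta_n$ and $\xi_{n+1}$ by the following formulas, written in the units of stage $n$:
\begin{equation}\label{eq:edges}
\begin{aligned}
W_B&=\e^4+\tfrac12\e^{-9}s^2\,,&\qquad\zeta_n&=\xi_n+W_B-\e^{-3}s\,,\\
W_S&=\e^4+\tfrac12s^2\,,&\qquad\xi_{n+1}&=\zeta_n+W_S+1\,.
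\end{aligned}
\end{equation}
In the same units, \emph{stage $n$} consists of two slabs with velocity spread $\eta=n^{-\beta-4}$:
\begin{itemize}
\item the \emph{barrier} $B_n$, with mass $\e^{-9}$, edge $\xi_n$ and width $W_B$;
\item the \emph{signal} $S_n$, with mass $1$, edge $\zeta_n$ and width $W_S$.
\end{itemize}
At time $0$ the slabs are arranged from left to right in the order
\begin{equation}\label{eq:order}
B_{n_0},\ S_{n_0},\ B_{n_0+1},\ S_{n_0+1},\ \dots
\end{equation}
By \eqref{eq:edges}, the second derivative of the edge of each slab is the total mass of the slabs which precede it in \eqref{eq:order}.

We let $f_0$ be the sum of all the stages, and $f_0^N$ the sum of the stages $n_0\leq n\leq N$. In the original units, stage $n$ has mass at most $C_\e\mu_n$, and $|\xi_{n+1}-\xi_n|+|\dot\xi_{n+1}-\dot\xi_n|\leq C_\e\mu_n$ at time $0$. The initial positions and velocities in stage $n$ lie within $C_\e\mu_n$ of those of $\xi_n$. So $f_0$ is integrable and compactly supported. On each slab of stage $n$,
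\begin{equation}\label{eq:height}
f_0=\frac{m}{2\eta\,W(s_0)}\cdot\frac{1}{\mu_n\theta_n^3}\simeq\frac{n^{\beta+8}}{\mu_n}\,.
\end{equation}
In particular $\log(e+f_0)\geq n$ there, and the integral of $f_0^2$ over stage $n$ is at most $C_\e n^{\beta+8}$. Hence $\cN_\kappa(f_0)<\infty$ for $\kappa=\beta+10$.

\subsection{Evolution of the truncated data}

We fix $N\geq n_0$ and study the solution with datum $f_0^N$ in the accelerated frame. In this subsection $C$ and the constants implicit in $O(\cdot)$ are independent of $\e$, $n$ and $N$.

For a given particle, let $\Delta=X-Y_\ell$ be the deviation from its reference trajectory. Let $A^+$ be the mass on its left that belongs to slabs following its own in \eqref{eq:order}. Let $A^-$ be the mass on its right that belongs to slabs preceding its own.

\begin{lemma}\label{lem:dev}
If $n_0$ is large enough, every particle of stage $n$ satisfies, in the units of stage $n$ and for $s_0\leq s\leq1$,
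\[
\Big|\dot\Delta(s)-\int_{s_0}^s(A^+-A^-)\,ds'\Big|\leq\e^4\,,\qquad
\Big|\Delta(s)-\int_{s_0}^s(s-s')(A^+-A^-)\,ds'\Big|\leq\e^4\,.
\]
\end{lemma}

\begin{proof}
We have $\Delta(s_0)=0$ and $|\dot\Delta(s_0)|\leq\eta$. By \eqref{eq:left} and Proposition \ref{prop:order}, applied with $b=\e^{13}$ or $b=\e^4$,
\[
|\ddot\Delta-(A^+-A^-)|\leq\beta^2\eta\,(n+3)^{\beta+1}\,.
\]
The time interval has length $n+2$, so both errors are at most $2\beta^2n^{-\beta-4}(n+3)^{\beta+3}$. This tends to zero as $n\to\infty$.
\end{proof}

Let $\cB_n=\bigcup_{n\leq k\leq N}B_k$. The next proposition shows that the outcomes of the stages alternate.

\begin{proposition}\label{prop:switch}
For $n_0\leq n\leq N$ the following statements hold in the units of stage $n$.
\begin{itemize}
\item[\rm(i)] For $0\leq t\leq T_n$, the set $S_n\cup\cB_n$ lies to the right of all the stages $j<n$, and $X\geq\xi_n-1$ on it.
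\item[\rm(ii)] At time $T_n$ we have $V\geq\dot\xi_n-1$ on $\cB_n$.
\item[\rm(iii)] If $N-n$ is even, then at time $T_n$ the set $S_n$ lies to the left of $\cB_n$, and on $S_n$
\[
X\leq\xi_n\,,\qquad-2\e^{-3}\leq V-\dot\xi_n\leq-\tfrac12\e^{-3}\,.
\]
\item[\rm(iv)] If $N-n$ is odd, then at time $T_n$ we have $V\geq\dot\xi_n-1$ on $S_n$.
\end{itemize}
\end{proposition}

\begin{proof}
We argue by downward induction, assuming the statement for all indices in $(n,N]$. Define
\[
\begin{array}{lll}
\cG=\cB_{n+1}\cup S_{n+1}\,,&\nu=\e^4\,,&\text{if $N-n$ is even},\\
\cG=\cB_{n+1}\,,&\nu=\e^2\,,&\text{if $N-n$ is odd}.
\end{array}
\]
Slabs with index larger than $N$ are understood to be empty, so the case $n=N$ is included. Unless stated otherwise, we use the units of stage $n$.

\medskip
\noindent\textit{Step 1: Separation of the stages.} At time $0$ the compact sets
\begin{equation}\label{eq:list}
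B_{n_0},\ S_{n_0},\ \dots,\ B_{n-1},\ S_{n-1},\ B_n\cup S_n,\ \cG
\end{equation}
are ordered from left to right. We claim that they remain so on $[0,T_n]$. Let $t^*$ be the first time in $[0,T_n]$ at which two of them touch, or $t^*=T_n$ if there is none. We estimate their positions on $[0,t^*]$.

The slabs missing from \eqref{eq:list} are the signals $S_k$ with $k\geq n+2$, together with $S_{n+1}$ when $N-n$ is odd. By (i) for the index $k$, such a signal does not contribute to $A^+$ for a particle of a stage $j\leq n$ before time $t_k$. In the units of stage $j$, its contribution to the two integrals in Lemma \ref{lem:dev} is therefore at most
\begin{equation}\label{eq:noise}
\e^{2(k-j)}(k-j+1)^2\,.
\end{equation}
The sum of \eqref{eq:noise} over $k\geq j+2$ is $O(\e^4)$, and the term $k=j+1$ is $O(\e^2)$.

Consider first a stage $j<n$, in its own units. Here $A^-=0$, and only signals with $k\geq j+2$ contribute to $A^+$. So $\Delta=O(\e^4)$. For $t\leq T_n$ we have $s\leq-\frac12$. By \eqref{eq:edges}, the reference gap between $B_j$ and $S_j$ is then at least $\frac12\e^{-3}$, and the one between $S_j$ and $\xi_{j+1}$ equals $1$.

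Consider next stage $n$. Let $s_c$ be the first time at which $B_n$ and $S_n$ touch, with $s_c=+\infty$ if this does not happen by time $t^*$. These two slabs contribute to each other's $A^\pm$ only after $s_c$, and by at most $\e^{-9}$. Hence on $B_n\cup S_n$
\begin{equation}\label{eq:dev}
|\Delta|\leq C\nu+\e^{-9}(s-s_c)_+^2\,,\qquad|\dot\Delta|\leq C\nu+\e^{-9}(s-s_c)_+\,.
\end{equation}
Their reference gap is $-\e^{-3}s$, so
\begin{equation}\label{eq:sc}
s_c\geq-C\e^3\nu\,.
\end{equation}
Since $s\leq2\e^6$ and $\nu\leq\e^2$, we deduce that
\begin{equation}\label{eq:crude}
|\Delta|\leq C\e\qquad\text{on }B_n\cup S_n\,.
\end{equation}
By \eqref{eq:edges}, the reference trajectories of stage $n$ lie in $[\xi_n-2\e^3,\,\xi_{n+1}-1+2\e^3]$ for $s\leq2\e^6$. Therefore
\begin{equation}\label{eq:box}
\xi_n-C\e\leq X\leq\xi_{n+1}-1+C\e\qquad\text{on }B_n\cup S_n\,.
\end{equation}

Consider finally $\cG$. The induction hypothesis gives $X\geq\xi_{n+1}-\e^2$ up to time $T_{n+1}$, and $V\geq\dot\xi_{n+1}-\e^2$ at that time. From $T_{n+1}$ to $t^*$ all the stages $j\leq n$ are on the left of $\cG$, so $\ddot X\geq\ddot\xi_{n+1}$. This lasts at most two units of time. Thus on $\cG$
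\begin{equation}\label{eq:G}
X\geq\xi_{n+1}-3\e^2\quad\text{for }t\leq t^*\,,\qquad V\geq\dot\xi_{n+1}-\e^2\quad\text{for }T_{n+1}\leq t\leq t^*\,.
\end{equation}

For small $\e$ these estimates leave a positive gap between any two consecutive sets in \eqref{eq:list} at time $t^*$. The claim follows, and all the estimates above hold on $[0,T_n]$.

\medskip
\noindent\textit{Step 2: Proof of {\rm(i)} and {\rm(ii)}.} Statement (i) follows from Step 1 and \eqref{eq:box}. On $B_n$ we have $A^-=0$, so Lemma \ref{lem:dev} gives
\begin{equation}\label{eq:B}
X\geq\xi_n-\e^4\,,\qquad V\geq\dot\xi_n+\ell\,\dot W_B-\e^4\qquad\text{on }B_n\,.
\end{equation}
At time $T_n$,
\begin{equation}\label{eq:final}
\dot W_B=2\e^{-3}\,,\qquad\dot W_S\geq0\,,\qquad\dot\xi_{n+1}\geq\dot\zeta_n=\dot\xi_n+\e^{-3}\,.
\end{equation}
Together with \eqref{eq:B} and \eqref{eq:G}, this proves (ii).

\medskip
\noindent\textit{Step 3: An undisturbed signal passes.} Let $N-n$ be even, so that $\nu=\e^4$. Put $h=\e^{13/2}$. By \eqref{eq:sc} we have $s_c\geq-h$. Then \eqref{eq:dev} gives $\Delta(h)=O(\e^4)$ and $\dot\Delta(h)=O(\e^{-5/2})$. Moreover $W_B$ and $W_S$ are $O(\e^4)$ at $s=h$, and their derivatives are $O(\e^{-5/2})$. Hence, on $S_n$ and at $s=h$,
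\[
X-\xi_n=-\e^{7/2}+O(\e^4)\,,\qquad V-\dot\xi_n=-\e^{-3}+O(\e^{-5/2})\,.
\]
In particular $S_n$ is contained in $\{x<\xi_n-\e^4\}$. As long as this persists, $S_n$ lies to the left of $B_n$ by \eqref{eq:B}, hence of $\cB_n$. The mass on the left of its particles then consists of the stages $j<n$ and of parts of the signals $S_k$ with $k\geq n$. So $0\leq\ddot X-\ddot\xi_n\leq2$, and $V-\dot\xi_n$ remains equal to $-\e^{-3}+O(\e^{-5/2})$. This is negative, so the inclusion persists up to $T_n$, and (iii) follows.

\medskip
\noindent\textit{Step 4: Motion of the previous signal.} Let now $N-n$ be odd, so that (iii) holds for $n+1$. The time $T_{n+1}$ corresponds to some $s_1\in[-1,-\frac34]$. At that time $S_{n+1}$ lies between $B_n$ and $\cG$, and on $S_{n+1}$
\[
\xi_{n+1}-\e^2\leq X\leq\xi_{n+1}\,,\qquad-\frac2\e\leq V-\dot\xi_{n+1}\leq-\frac{1}{4\e}\,.
\]
Let $s_2$ be the first time in $[s_1,2\e^6]$ at which $S_{n+1}$ touches $B_n$ or $\cG$, or $s_2=2\e^6$ if there is none. On $[s_1,s_2]$, the mass on the left of a particle of $S_{n+1}$ differs from $\ddot\xi_{n+1}$ only through $S_n$ and the smaller signals. So $|\ddot X-\ddot\xi_{n+1}|\leq1$, and
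\begin{equation}\label{eq:speed}
-\frac3\e\leq V-\dot\xi_{n+1}\leq-\frac{1}{5\e}\qquad\text{on }S_{n+1}\,,\quad s_1\leq s\leq s_2\,.
\end{equation}
By \eqref{eq:G}, $S_{n+1}$ moves away from $\cG$ and cannot touch it. By \eqref{eq:speed} it stays in $\{x\geq\zeta_n-7/\e\}$, while $B_n$ lies in $\{x\leq\zeta_n+\e^{-3}s+C\e\}$ by \eqref{eq:crude}. Therefore $s_2\geq-8\e^2$. Recalling (i) for $n+1$, we conclude that
\begin{equation}\label{eq:late}
S_{n+1}\text{ lies to the right of }B_n\text{ for all }s<-8\e^2\,.
\end{equation}
On the other hand, for $-\frac12\leq s\leq-\frac14$, \eqref{eq:speed} gives $X\leq\xi_{n+1}-\frac{1}{20\e}\leq\zeta_n+2-\frac{1}{20\e}$ on $S_{n+1}$. Since $X\geq\zeta_n-C\e$ on $S_n$,
\begin{equation}\label{eq:early}
S_{n+1}\text{ lies to the left of }S_n\text{ for }-\tfrac12\leq s\leq-\tfrac14\,.
\end{equation}

\medskip
\noindent\textit{Step 5: A delayed signal is blocked.} We keep $N-n$ odd, and suppose that $s_c\leq2\e^6$. By \eqref{eq:sc}, $s_c\geq-\frac18$. On $S_n$ we have $A^-=0$ before $s_c$, and $A^+\geq\e^2$ during the interval in \eqref{eq:early}. Lemma \ref{lem:dev} gives
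\[
\Delta(s_c)\geq\frac{\e^2}{32}-\e^4\qquad\text{on }S_n\,.
\]
On $B_n$, the contribution of $S_{n+1}$ to $\Delta(s_c)$ is $O(\e^6)$ by \eqref{eq:late}. That of the smaller signals is $O(\e^4)$ by \eqref{eq:noise}. So $\Delta(s_c)\leq C\e^4$ on $B_n$. The gap between $B_n$ and $S_n$ at time $s_c$ is thus at least
\[
-\e^{-3}s_c+\frac{\e^2}{32}-C\e^4\geq\frac{\e^2}{32}-2\e^3-C\e^4>0\,,
\]
which is a contradiction. Hence $A^-=0$ on $S_n$ up to time $T_n$, and $\dot\Delta\geq-\e^4$ there. Now (iv) follows from \eqref{eq:final}.
\end{proof}

\subsection{Conclusion of the proof: a continuum of Lagrangian solutions}

Let $\varphi:\R\to[0,1]$ be continuous, equal to $1$ on $(-\infty,-2]$ and to $0$ on $[-1,\infty)$. For a solution $f$ with total mass $M$ we set, in the original frame and units,
\[
J(f)=\frac{1}{\mu_{n_0}}\iint\varphi\Big(\frac{v+MT_{n_0}/2}{\mu_{n_0}\theta_{n_0}}\Big)f(T_{n_0},x,v)\,dx\,dv\,.
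\]
This quantity is continuous under narrow convergence of $f(T_{n_0})$. Let $f^N$ be the solution with datum $f_0^N$, and apply Proposition \ref{prop:switch} with $n=n_0$. If $N-n_0$ is even, all of $S_{n_0}$ is counted, so $J(f^N)\geq1$. If $N-n_0$ is odd, only the signals $S_k$ with $k>n_0$ can contribute, so $J(f^N)\leq2\e^2\leq\frac12$.

For $\alpha\in[0,1]$ let $f^{N,\alpha}$ be the solution with the bounded datum $(1-\alpha)f_0^N+\alpha f_0^{N+1}$. By \eqref{eq:stab}, $J(f^{N,\alpha})$ is continuous in $\alpha$. Given $a\in[\frac12,1]$, we can therefore choose $\alpha_N$ such that $J(f^{N,\alpha_N})=a$. The corresponding data converge to $f_0$ in $L^1$. Lemma \ref{lem:comp} yields a global solution $f^{(a)}$ with datum $f_0$ and $J(f^{(a)})=a$. Different values of $a$ give different solutions. We finally check their properties.
\begin{itemize}
\item \emph{Energy.} On bounded time intervals the supports of the $f^{N,\alpha_N}$ lie in a fixed compact set. So conservation of \eqref{eq:energy} passes to the weak limit.

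\item \emph{Spatial density.} The initial velocities in stage $n$ lie in an interval of length $C_\e\mu_n$. By Proposition \ref{prop:density} and \eqref{eq:height}, this stage carries at all times a spatial density at most $C_\e n^{\beta+8}$. Its mass is at most $C_\e\e^{2n}$. Hence, uniformly in $N$, $\alpha$ and $t$,
\[
\|\rho^{N,\alpha}(t)\|_{L^q}\leq C_\e\sum_{n\geq n_0}n^{\beta+8}\e^{2n/q}\leq C_\e\,q^{\beta+9}\,.
\]
This bound passes to the limit.

\item \emph{Lagrangian structure.} By lower semicontinuity, $\|f^{(a)}_t\|_{L^{3/2}}\leq\|f_0\|_{L^{3/2}}$. By the previous point, the vector field $(v,E)$ of $f^{(a)}$ belongs to $L^\infty_tW^{1,3}_{\rm loc}$. So $f^{(a)}$ is Lagrangian by (F3).
\end{itemize}
This completes the proof of Theorem \ref{thm:nonuniq}. \qed

\end{document}
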